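\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand\sO{{\mathcal O}}
\newcommand\sI{{\mathcal I}}
\newcommand\sG{{\mathcal G}}
\newcommand\sS{{\mathcal S}}
\newcommand\sJ{{\mathcal J}}
\newcommand\sX{{\mathcal X}}
\newcommand\sV{{\mathcal V}}
\newcommand\PP{{\mathbf P}}
\newcommand\one{{\mathbf 1}}
\newcommand\Lt{\otimes^{\mathbf L}}

\begin{document}
\title{Regularity and Product Expansion for Reed--Solomon Codes over Prime Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\def\thefootnote{}
\footnotetext{keywords: Reed--Solomon codes; product expansion; multigraded regularity; Frobenius powers.}

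\begin{abstract}
We prove a vanishing theorem for arrangements of flats in a product of projective lines. We deduce that any number of Reed--Solomon codes over a prime field, on arbitrary evaluation sets, are product-expanding when the sum of their rates is less than one, and that this threshold is sharp.
\end{abstract}

\section{Introduction}\label{S1}

In \cite{ps} Polishchuk and Spielman proved that a function on a grid which is close to a polynomial of low degree along the rows and along the columns is close to a bivariate polynomial of low degree. Their theorem became a basic tool for probabilistically checkable proofs. The property it expresses makes sense in any dimension, and it is the hypothesis on the local codes in the recent constructions of quantum locally testable codes (\cite{dlv}, \cite{gj}, \cite{chlt}).

Let $A_1,\dots,A_t$ be nonempty finite subsets of a field $K$. Put $n_j=|A_j|$ and $\Omega=A_1\times\dots\times A_t$. A \emph{$j$-line} is a subset of $\Omega$ obtained by fixing all coordinates but the $j$-th. For $w\in K^\Omega$ let $|w|$ be the size of the support of $w$, and let $|w|_j$ be the number of $j$-lines which meet this support.

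\begin{definition}[Kalachev and Panteleev \cite{kp1}]\label{d1}
Let $C_j\subseteq K^{A_j}$ be linear codes, and let $C^{(j)}\subseteq K^\Omega$ be the space of functions whose restriction to every $j$-line lies in $C_j$. The codes $C_1,\dots,C_t$ are \emph{$\rho$-product-expanding} if every $w\in C^{(1)}+\dots+C^{(t)}$ can be written as $w=\sum w_j$ with $w_j\in C^{(j)}$ and
$$\rho\sum_j n_j|w_j|_j\le |w|.$$
\end{definition}

The Reed--Solomon code of dimension $k_j$ on $A_j$ consists of the polynomials of degree less than $k_j$, and its rate is $k_j/n_j$. In this language \cite{ps} says that two Reed--Solomon codes on arbitrary sets are $\rho(\delta)$-product-expanding if their rates add up to at most $1-\delta$ (see \cite[\S 3.6.2]{gg}). The problem we consider is whether this remains true for $t\ge 3$.

Kalachev showed in \cite{k} that the case $t\geq3$ does not follow from the expansion of pairs: three Reed--Solomon codes of rate $1/3$ may have $\rho\le 1/n$. There are positive results for random codes over large fields (\cite{kp2}, \cite{crs}) and for Reed--Solomon codes on random subsets of exponentially large fields (\cite{lll}). Gay and Jeronimo \cite{gj} and Chen, Huang, Liu and Tang \cite{chlt} treat all rates, for special norm-one sets of different sizes in characteristic $2$. Ding and Hsieh \cite{dh} treat three algebraic geometry codes of low rate. Their proof needs curves of large gonality, so it excludes Reed--Solomon codes, and they leave open four or more factors. None of these results covers arbitrary evaluation sets, or even the full-length codes over $\mathbb F_p$, at any positive rate.

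We solve the problem for every $t$ over prime fields, and more generally whenever the characteristic is zero or at least the length. We regard $\Omega$ as a subset of $X=(\PP^1)^t$, with affine coordinates $x_1,\dots,x_t$.

\begin{definition}\label{d2}
For $J\subseteq\{1,\dots,t\}$ and $a\in\prod_{j\in J}A_j$, the \emph{flat} $W(J,a)\subseteq X$ is the subvariety defined by $x_j=a_j$, $j\in J$. For a polynomial $F$, we denote by $Z(F)$ the reduced union of the flats on whose affine part $F$ vanishes identically.
\end{definition}

In section \ref{S2} we use multigraded regularity to study the Frobenius powers of the ideal of a union of flats. We first work on the closure of a linear space, where we compare the eigenvalues of the Euler operator with its eigenvalues at infinity. This is where the bound on the sum of the rates appears. We then pass to other varieties by a degeneration.

In section \ref{S3} we obtain the following vanishing theorem:

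\begin{theorem}\label{t1}
For every $t$ there is a constant $\kappa=\kappa(t)>1$ with the following property. Let $K$ be algebraically closed, let $0<\delta\le1$, and let $d_j\le n_j$ be integers with
$$\frac{d_1}{n_1}+\dots+\frac{d_t}{n_t}\ge t-1+\delta .$$
Let $F$ be a polynomial of degree at most $e_j\le\delta n_j/\kappa$ in $x_j$, for all $j$. Assume that $K$ has characteristic $0$ or characteristic $p>\max(\kappa/\delta,e_1,\dots,e_t)$. Then
$$H^i\big(X,\sI_{Z(F)}(d_1-1,\dots,d_t-1)\big)=0\quad\text{for all } i>0.$$
\end{theorem}

Nothing is assumed about the singularities of $F$. From this we deduce our main result:

\begin{theorem}\label{t2}
Let $t\ge2$ and $r_1,\dots,r_t\in(0,1)$. The following are equivalent:
\begin{enumerate}
\item[(i)] $r_1+\dots+r_t<1$.
\item[(ii)] There is $\rho>0$ such that, for every prime $p$, any $t$ Reed--Solomon codes over $\mathbb F_p$ of rates at most $r_1,\dots,r_t$ are $\rho$-product-expanding.
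\end{enumerate}
If $\delta=1-\sum r_j>0$, one can take $\rho=t^{-1}(\delta/\kappa)^t$. The same $\rho$ works over every field of characteristic $0$ or of characteristic at least $\max n_j$.
\end{theorem}

For equal rates the threshold is thus $1/t$. At the end of the paper we show that some hypothesis on the characteristic is necessary.

The passage from Theorem \ref{t1} to Theorem \ref{t2} follows earlier work: inner generation comes from \cite{kp2}, the polynomial hull of a support from \cite{chlt}, and the translation into an extension problem for sections from \cite{dh}. In the proof of Theorem \ref{t1} we use Frobenius splitting as in \cite{mr}, and we combine Frobenius with regularity as in \cite{ar}. The comparison of eigenvalues is analogous to the conditions on residues in \cite{ev}.

Inequalities between vectors are taken entry by entry, and an integer $c$ in place of a vector means $(c,\dots,c)$. We write $\one_J$ for the indicator vector of $J$, $\one_j$ for $\one_{\{j\}}$, and $D(J)=\sum_{j\in J}D_j$. For a complex, $H^i$ denotes hypercohomology.

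\section{Regularity on $\PP^1\times\dots\times\PP^1$}\label{S2}

In this section $K$ is algebraically closed of characteristic $p>0$, and $q\geq p$ is a power of $p$. The ideal generated by the $q$-th powers of the sections of an ideal $\sI$ is denoted by $\sI^{[q]}$. On a smooth variety Frobenius is flat, so $\sI^{[q]}$ is the Frobenius pull-back of $\sI$, and this operation commutes with finite intersections.

Let $Y=(\PP^1)^t$ have affine coordinates $y_1,\dots,y_t$. We identify $\sO(D)$ with the sheaf of rational functions having poles of order at most $D_j$ along $y_j=\infty$ and no other poles. We use a strong form of the multigraded regularity studied in \cite{ms} and \cite{bm}.

\begin{definition}
A coherent sheaf $\sG$ on $Y$ is \emph{regular} if $H^i(\sG(D))=0$ for all $i>0$ and all $D\ge-1$.
\end{definition}

Every coherent sheaf has a regular twist, since it has a finite resolution by sums of line bundles. If $\sG$ is regular and $\pi$ is the projection onto some of the factors, then $R^i\pi_*\sG=0$ for $i>0$ and $\pi_*\sG$ is regular, by the Leray spectral sequence and Serre vanishing.

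\begin{lemma}\label{l1}
Let $Y'\subseteq Y$ be a closed subscheme and let $c\ge1$ be such that $\sO_{Y'}(c)$ is regular. For every regular sheaf $\sG$ on $Y'$ there is an exact sequence $0\to\sG'(-c)\to\sO_{Y'}^{N}\to\sG\to0$ with $\sG'$ regular.
\end{lemma}

\begin{proof}
We argue as in \cite[Lecture 14]{m} and \cite[\S2]{bm}. Tensor the sequences $0\to\sO(-\one_j)\to\sO^2\to\sO(\one_j)\to0$ with the nonnegative twists of $\sG$. We find that $H^0(\sG)\otimes H^0(\sO(D))\to H^0(\sG(D))$ is onto for all $D\ge0$. Hence $H^0(\sG)\otimes\sO_{Y'}\to\sG$ is onto, and its kernel has no higher cohomology in degrees $D\ge c-1$.
\end{proof}

Let $\Lambda\subseteq K^t$ be a linear subspace. A \emph{circuit} is a minimal support $\Gamma$ of a nonzero linear form vanishing on $\Lambda$. This form $L_\Gamma$ is unique up to a scalar. Every linear form vanishing on $\Lambda$ is a combination of the $L_\Gamma$ with $\Gamma$ in its support. Let $Y_\Lambda\subseteq Y$ be the zero scheme of all the sections $L_\Gamma\in H^0(\sO(\one_\Gamma))$. It is the closure of $\Lambda$ (see \cite{ab}), but we only use its equations. A set is \emph{cyclic} if it is a union of circuits. For a family $\sJ$ of subsets of $\{1,\dots,t\}$ we consider the ideal sheaf
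$$\sI_\sJ=\bigcap_{J\in\sJ}(y_j: j\in J).$$

\begin{remark}\label{r1}
Let $\Lambda\setminus j$ be the projection of $\Lambda$ which forgets $y_j$, and let $\Lambda/j=\Lambda\cap\{y_j=0\}$. The circuits of $\Lambda\setminus j$ are the circuits not containing $j$, and every circuit form of $\Lambda/j$ is the restriction of some $L_\Gamma$. Hence $Y_\Lambda$ projects into $Y_{\Lambda\setminus j}$, and $Y_\Lambda\cap\{y_j=0\}\subseteq Y_{\Lambda/j}$ as schemes. If $\sJ$ consists of cyclic sets, then
$$\sJ\setminus j=\{J\in\sJ: j\notin J\},\qquad \sJ/j=\{J\setminus\{j\}:J\in\sJ\}$$
consist of cyclic sets for $\Lambda\setminus j$ and $\Lambda/j$ respectively.
\end{remark}

For $D\in\mathbb Z^t$ put
$$m(D)=p-\sum_j\max(p-D_j,0).$$
This function is nondecreasing, $m(D)\le D_j$ for all $j$, and $m(D-k)\ge m(D)-tk$ for $k\geq0$. It does not decrease when a coordinate is omitted.

\begin{proposition}\label{p1}
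There are integers $0=\mu_0\le\mu_1\le\cdots$, independent of $K$, with the following property. Let $\sJ$ be a family of cyclic sets for $\Lambda\subseteq K^t$, and let $\sG$ be a regular sheaf on $Y_\Lambda$. If $m(D)\ge\mu_t$, then
$$H^i\big(Y,\sI_\sJ^{[p]}\Lt\sG(D)\big)=0\quad\text{for all }i>0.$$
\end{proposition}

\begin{proof}
We use induction on $t$, the case $t=0$ being trivial. Write $T^i(-)=H^i(\sI_\sJ^{[p]}\Lt-)$. Let $\sS_I$ be the structure sheaf of $Y_\Lambda\cap\{y_j=\infty,\ j\in I\}$, and let $\sS=\sS_\emptyset$.

\emph{Step 1: restriction to infinity.} Call \emph{auxiliary} the sheaves $\sS_I$, together with the kernels, images and cokernels of the maps $\sS_I(-\one_j)\to\sS_I$ given by the sections $1$ and $y_j$. There is $c\ge1$, depending only on $t$, such that the twist by $c$ of every auxiliary sheaf is regular. Indeed, all the $Y_\Lambda$ are geometric fibres of one family over an affine space over $\mathbb Z$, which parametrizes a linear form, possibly zero, for each subset of $\{1,\dots,t\}$. Over the generic point of an integral subscheme of the base, resolve the auxiliary sheaves by sums of line bundles. By generic flatness the sheaves and their resolutions specialize over a dense open set. Noetherian induction gives $c$.

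Put $\mu=\mu_{t-1}+tc$, and assume $m(D)\ge\mu$ in Steps 1 and 2. Near $y_j=\infty$ the ideal $\sI_\sJ$ is the pull-back of $\sI_{\sJ\setminus j}$. By Remark \ref{r1} and induction, $T^i(\mathcal A(D))=0$ for $i>0$ whenever $\mathcal A$ is an auxiliary sheaf on one of the divisors $y_j=\infty$. Set
$$M_\emptyset(D)=T^1(\sS(D)),\qquad M_I(D)=T^0(\sS_I(D))\quad(I\ne\emptyset).$$
For $j\notin I$ we factor $1:\sS_I(-\one_j)\to\sS_I$ through its image. The kernel and the cokernel $\sS_{I\cup\{j\}}$ are sheaves on a divisor at infinity, and so is the image if $I\neq\emptyset$. We get exact sequences
\begin{gather}
M_{\{j\}}(D)\to M_\emptyset(D-\one_j)\to M_\emptyset(D)\to0,\label{e1}\\
M_I(D-\one_j)\to M_I(D)\to M_{I\cup\{j\}}(D)\to0\qquad(I\ne\emptyset).\label{e2}
\end{gather}
We also get $T^i(\sS(D-\one_j))\cong T^i(\sS(D))$ for $i\ge2$. Letting $D$ grow, Serre vanishing gives $T^i(\sS(D))=0$ for $i\ge2$.

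\emph{Step 2: $M_\emptyset(D)=0$ if no member of $\sJ$ contains $1$, or if $D_1\ge p+c$.} Let $\sI'$ and $\sI''$ be the pull-backs to $Y$ of $\sI_{\sJ\setminus1}^{[p]}$ and $\sI_{\sJ/1}^{[p]}$. Push forward along the projection which forgets $y_1$, and use induction. This gives
\begin{equation}\label{e3}
H^i\big(\sI'\Lt\sS(k,D_2,\dots,D_t)\big)=0\qquad(i>0,\ k\ge c).
\end{equation}
Since $D_1\ge\mu\ge c$, the first case follows. In the second case we use the exact sequence
$$0\to\sI'(-p\one_1)\xrightarrow{y_1^p}\sI_\sJ^{[p]}\to\sI''\otimes\sO/(y_1^p)\to0,$$
which one checks on monomials. The first term is handled by \eqref{e3}. The last term is filtered by copies of $\sI''\Lt\sO/(y_1)$. The two homology sheaves of $\sO/(y_1)\Lt\sS$ are auxiliary sheaves on $Y_{\Lambda/1}$, so induction applies to them.

\emph{Step 3: the Euler operator.} Let $\partial_j=\partial/\partial y_j$. A computation at infinity shows that both $\partial_j$ and $y_j\partial_j-E_j$ map $\sO(E)$ to $\sO(E-\one_j)$. Put
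$$\theta=\sum_jy_j\partial_j,\qquad\partial_v=\sum_jv_j\partial_j\quad(v\in\Lambda).$$
As $\partial_vL_\Gamma=0$ and $\theta L_\Gamma=L_\Gamma$, these operators act on all the sheaves $\sS_I(E)$.

We compute $T^i$ with the Taylor resolution of $\sI_\sJ^{[p]}$ (see \cite[Exercise 17.11]{ei}). Its terms are sums of line bundles $\sO(-p\one_H)$. The nonzero entries of its differentials are, up to sign, monomials in the $y_j^p$, and these commute with all derivations. So $\theta$ and the $\partial_v$ act on $M_I(D)$, compatibly with \eqref{e1} and \eqref{e2}. Put
$$\overline M_I(D)=M_I(D)\Big/\sum_{v\in\Lambda}\partial_vM_I(D).$$
Since $\theta\partial_v=\partial_v(\theta-1)$, the operator $\theta$ acts on this quotient. The sequences \eqref{e1} and \eqref{e2} remain exact for the $\overline M_I$. The $\partial_v$ commute and $\partial_v^p=0$, so $\overline M_I(D)=0$ implies $M_I(D)=0$.

Let $I^c$ be the complement of $I$, and let $s$ be the dimension of the projection of $\Lambda$ to $K^{I^c}$. We claim that
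\begin{equation}\label{e4}
\theta=D(I)-s\quad\text{on the image of }M_I(D-\one_{I^c})\to\overline M_I(D).
\end{equation}
Choose $v_1,\dots,v_s\in\Lambda$ whose projections form a basis, and linear forms $\ell_1,\dots,\ell_s$ in the variables of $I^c$ with $\ell_k(v_l)=\delta_{kl}$. For $j\notin I$ the form $\lambda_j=y_j-\sum_kv_{kj}\ell_k$ vanishes on $\Lambda$. It is therefore a combination of forms $L_\Gamma$ with $\Gamma\subseteq I^c$. For a local section $g$ of $\sO(E-\one_{I^c})$ we have
$$\theta g=\sum_k\partial_{v_k}(\ell_kg)-sg+\sum_{j\in I}y_j\partial_jg+\sum_{j\notin I}\lambda_j\partial_jg-\sum_{j\in I}\sum_kv_{kj}\ell_k\partial_jg .$$
In $\sS_I(E)$ the last two terms are zero, and $\sum_{j\in I}y_j\partial_jg=E(I)g$. We apply this with $E=D-p\one_H$, so that $E(I)=D(I)$ in $K$. The result is an identity between maps of complexes, and it proves \eqref{e4}.

Now let $I\ne\emptyset$ and $m(D)\ge\mu+t(t-|I|)$. We claim that every eigenvalue of $\theta$ on $\overline M_I(D)$ has the form
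\begin{equation}\label{e5}
D(I')-k,\qquad I'\supseteq I,\quad 0\le k\le t(t-|I|+1).
\end{equation}
Pass from $D-\one_{I^c}$ to $D$ one coordinate at a time, and use \eqref{e2}. This filters $\overline M_I(D)$. The first piece is the image in \eqref{e4}. The others are quotients of spaces $\overline M_{I\cup\{j\}}(D')$ with $j\notin I$ and $D-1\le D'\le D$. The claim follows by descending induction on $|I|$.

If $I=\{1\}$ and $1$ belongs to a circuit $\Gamma$, we may take $I'\ne\{1\}$ in \eqref{e5}. In fact on $y_1=\infty$ the section $L_\Gamma$ becomes a nonzero multiple of the section $1$ of $\sO(\one_{\Gamma\setminus\{1\}})$. Thus $\sS_I(-\one_{I^c})\to\sS_I$ is zero, and so is the first piece of the filtration.

\emph{Step 4: comparison of the eigenvalues.} Assume that
$$m(D)\ge\mu+t^2,\qquad D_j\le p-c-t-1\quad(j\ge2).$$
We prove that $M_\emptyset(D)=0$, by descending induction on $D_1$. By Step 2 we may suppose that $1$ belongs to a circuit, that $D_1<p+c$, and that $M_\emptyset(E)=0$ for $E=D+\one_1$.

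Suppose $M_\emptyset(D)\ne0$. By \eqref{e1} the map $M_\emptyset(D-1)\to M_\emptyset(D)$ is onto, so by \eqref{e4} the operator $\theta$ acts on $\overline M_\emptyset(D)\neq0$ as $-\dim\Lambda$. Again by \eqref{e1}, this space is a quotient of $\overline M_{\{1\}}(E)$. Hence there are $I'\supsetneq\{1\}$ and $0\le k\le t^2$ such that $p$ divides
$$N=\sum_{j\in I'}(p-E_j)+k-\dim\Lambda .$$
But $N\ge-c+(c+t+1)-t=1$ and $N\le p-m(E)+t^2<p$, a contradiction.

Next let $D$ be any vector with $m(D)\ge\mu':=\mu+t^2+t(c+t+1)$. Replace $D_j$ by $\min(D_j,p-c-t-1)$ for $j\geq2$, and apply what we have just proved and \eqref{e1}. With Step 1, this shows that $T^i(\sS(D))=0$ for all $i>0$.

Finally put $\mu_t=\mu'+t^2c$. If $m(D)\ge\mu_t$ and $i>0$, Lemma \ref{l1} yields regular sheaves $\sG_k$ on $Y_\Lambda$ and injections
$$T^i(\sG(D))\hookrightarrow T^{i+1}(\sG_1(D-c))\hookrightarrow\dots\hookrightarrow T^{i+t}(\sG_t(D-tc)).$$
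The last group is zero because $\dim Y=t$.
\end{proof}

For higher Frobenius powers we can drop the regularity of $\sG$.

\begin{corollary}\label{c1}
Let $\Lambda$ and $\sJ$ be as above, and let $m(\beta)\ge\mu_t$. Let $P$ be a product of projective lines, $\pi:P\times Y\to Y$ the projection, and $\sG$ a coherent sheaf on $P\times Y_\Lambda$. There is $N$ such that, for $q/p\ge N$, $\alpha\ge N$ and $i>0$,
$$H^i\Big(\pi^*\sI_\sJ^{[q]}\Lt\sG\big(\alpha,\tfrac qp(\beta+2)\big)\Big)=0.$$
\end{corollary}

\begin{proof}
Take $N\geq1$ such that $\sG(N)$ is regular. Put $q'=q/p$, and let $\phi$ be the absolute $q'$-th power Frobenius of $Y$. The sheaf $\sG(\alpha,2q')$ has no higher direct images under $\pi$. The sheaf $\sG'=\phi_*\pi_*\sG(\alpha,2q')$ on $Y_\Lambda$ is regular, because $H^i(\sG'(D))=H^i(\sG(\alpha,q'(D+2)))$. By the projection formula the group in the statement is $H^i(\sI_\sJ^{[p]}\Lt\sG'(\beta))$, and Proposition \ref{p1} applies.
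\end{proof}

We now return to $X$. Let $V\subseteq X$ be an integral closed subvariety. We say that a flat $W(J,a)$ is \emph{cyclic for $V$} if, for each $j\in J$, there is a polynomial $u$ in the variables $x_J=(x_i)_{i\in J}$ such that
$$u=0\ \text{ on }V\cap\{x_J\text{ finite}\},\qquad u(a)=0,\qquad\frac{\partial u}{\partial x_j}(a)\ne0 .$$

\begin{proposition}\label{p2}
Let $Z$ be the reduced union of a set of flats which are cyclic for $V$, and let $m(\beta)\ge\mu_t$. There is $N$ such that $H^i(\sI_Z^{[q]}\Lt\sO_V(D))=0$ whenever $i>0$, $q/p\ge N$ and
$$D_j\ge\tfrac qp\,n_j(\beta_j+2)+N\quad\text{for all }j.$$
\end{proposition}

\begin{proof}
We deform each factor to the normal cone of $A_j$. Let $f_j=\prod_{a\in A_j}(x_j-a)$, and let $\sX_j\subset\PP^1\times\PP^1\times\mathbf A^1$ be the closure of the surface $f_j(x_j)=\tau y_j$. It is flat over the line $\mathbf A^1$ with coordinate $\tau$. For $\tau\ne0$ its fibre is the graph of $f_j/\tau$. For $\tau=0$ it is the union of the line $y_j=\infty$ and the lines $x_j=a$, $a\in A_j$. Let $\sX$ be the fibre product of the $\sX_j$ over $\mathbf A^1$. Over $\tau\neq0$ the coordinates $x$ identify $\sX$ with $X\times\mathbf G_m$. On each of these fibres, $\sO(\alpha,\gamma)$ restricts to $\sO(D)$ with $D_j=\alpha_j+n_j\gamma_j$.

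Let $\widetilde\sI_q$ be the intersection, over the given flats $W(J,a)$, of the $q$-th Frobenius powers of the ideals of $\{x_J=a,\ y_J=0\}\subseteq\sX$. The map $(y_j,\tau):\sX_j\to\PP^1\times\mathbf A^1$ is \'etale along $y_j=0$, since $f_j$ has simple roots. Thus, near a point where exactly the coordinates $y_H$ vanish, the map $(y_H,\tau)$ is flat and $\widetilde\sI_q$ is the pull-back of a monomial ideal in $y_H$. In particular $\widetilde\sI_q$ is a perfect complex. Its derived restriction to a fibre $\tau\ne0$ is $\sI_Z^{[q]}$.

Let $\sV\subseteq\sX$ be the closure of $V\times\mathbf G_m$. It is projective and flat over $\mathbf A^1$, and its special fibre $V_0$ does not depend on $q$. By semicontinuity it is enough to prove that
$$H^i\big(\widetilde\sI_q\Lt\sG(\alpha,\tfrac qp(\beta+2))\big)=0\qquad(i>0)$$
for $\sG=\sO_{V_0}$, when $q$ and $\alpha$ are large. After filtering $\sO_{V_0}$, we may instead take for $\sG$ a coherent sheaf on an integral subvariety $V'\subseteq V_0$.

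Let $B$ be the set of those $j$ for which $y_j$ is not identically $\infty$ on $V'$. For $j\in B$ the coordinate $x_j$ has a constant value $a_j\in A_j$ on $V'$. So $V'$ lies in a component $P\times Y_B$ of the special fibre of $\sX$, where $P$ has coordinates $x_j$, $j\notin B$, and $Y_B$ has coordinates $y_j$, $j\in B$. Let $\sJ$ be the family of the sets $J\subseteq B$ such that $W(J,a_J)$ is one of the given flats. By the local description above, the derived restriction of $\widetilde\sI_q$ to $P\times Y_B$ is the pull-back of $\sI_\sJ^{[q]}$.

For $j\in J\in\sJ$ take $u$ as in the definition of a cyclic flat, and write $u=\sum_{i\in J}(x_i-a_i)u_i$. Near the points of $V'$ where $y_J$ is finite, the function
$$\frac u\tau=\sum_{i\in J}y_i\,\frac{x_i-a_i}{f_i(x_i)}\,u_i$$
is regular on $\sX$ and vanishes on $\sV$. Hence the linear form
$$\sum_{i\in J}\frac{(\partial u/\partial x_i)(a_J)}{f_i'(a_i)}\,y_i$$
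vanishes on a dense open subset of $V'$. Its support is contained in $J$ and contains $j$. Let $\Lambda\subseteq K^B$ be the common kernel of all these forms. Then the members of $\sJ$ are cyclic for $\Lambda$, and $V'\subseteq P\times Y_\Lambda$. We conclude by Corollary \ref{c1}.
\end{proof}

\section{Expansion Criteria for Reed--Solomon Codes}\label{S3}

The components of $Z(F)$ need not be cyclic for a given $V$. We show that the exceptions which meet $V$ lie on a hypersurface of small degree not containing $V$, and we use induction on $\dim V$.

\begin{proof}[Proof of Theorem \ref{t1}]
Put $\kappa=\max(2^{t+1}t^3,\,2\mu_t+8t)$, $e=(e_1,\dots,e_t)$ and $Z=Z(F)$. We may assume $F\ne0$. Suppose first that the characteristic is $p>0$, and set
$$\beta_j=\Big\lfloor p\Big(\frac{d_j}{n_j}-\frac\delta{2t}\Big)\Big\rfloor-3,\qquad b^{(l)}_j=\frac{n_j(\beta_j+3)}p+l\,t2^te_j\quad(0\le l\le t).$$
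Then $m(\beta)\ge p\delta/2-4t\ge\mu_t$. Moreover $b^{(t)}\le d$, because $t^22^te_j\le\delta n_j/2t$. We prove the following statement by induction on $l$.

\medskip\noindent
$(*_l)$ \emph{Let $\sG$ be a coherent sheaf on $X$ whose support has dimension at most $l$, and let $k\in\mathbb Z$. For all large $q$ we have $H^i(\sI_Z^{[q]}\Lt\sG(D))=0$ for every $i>0$ and every $D\ge qb^{(l)}-k$.}
\medskip

This is clear for $l=0$. Let $l>0$. The sheaf $\sG$ has a finite filtration whose quotients are twists of structure sheaves of integral subvarieties of its support (\cite[I.7.4]{h}). Since $k$ is arbitrary, we may assume $\sG=\sO_V$, with $V$ integral of dimension $l$.

Let $Z_1$ be the union of the irreducible components of $Z$ which meet $V$. Near $V$ we have $\sI_Z=\sI_{Z_1}$. For each $J$ such that $Z_1$ has a component of the form $W(J,a)$, let $g_J(x_J)$ be obtained from $F$ by giving general values to the other variables.

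Let $W(J,a)$ be such a component and let $j\in J$. Then $g_J(a)=0$. As $W(J,a)$ is a maximal flat in $Z$, the polynomial $g_J$ is not identically zero on the line through $a$ in the direction $x_j$. Since $e_j<p$, some derivative $\partial^\nu g_J/\partial x_j^\nu$ is nonzero at $a$. This derivative is not identically zero on $V$, because $W(J,a)$ meets $V$. Let $\Delta_{J,j}$ be the first of the polynomials
$$g_J,\quad\partial g_J/\partial x_j,\quad\partial^2g_J/\partial x_j^2,\ \dots$$
which is not identically zero on $V$. We view it as a section of $\sO(\sum_{i\in J}e_i\one_i)$. The product $\Delta$ of all the $\Delta_{J,j}$ is a section of $\sO(h)$, with $0\le h\le t2^te$, and it is nonzero on $V$.

Let $Z_2$ be the union of the components $W(J,a)$ of $Z_1$ such that $\Delta_{J,j}(a)\ne0$ for all $j\in J$. These flats are cyclic for $V$. Indeed $\Delta_{J,j}\neq g_J$ for such a flat, and we can take for $u$ the preceding derivative, which vanishes on $V$ and hence at $a$. The section $\Delta$ vanishes on the other components of $Z_1$. Therefore multiplication by $\Delta^q$ factors as
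$$\sI_{Z_1}^{[q]}(-qh)\subseteq\sI_{Z_2}^{[q]}(-qh)\to\sI_{Z_1}^{[q]}.$$

Now let $D\ge qb^{(l)}-k$ with $q$ large, and let $i>0$. Consider the exact sequence
\begin{multline*}
H^i\big(\sI_Z^{[q]}\Lt\sO_V(D-qh)\big)\xrightarrow{\Delta^q}H^i\big(\sI_Z^{[q]}\Lt\sO_V(D)\big)\\
\to H^i\big(\sI_Z^{[q]}\Lt(\sO_V/\Delta^q)(D)\big).
\end{multline*}
The first map factors through $H^i(\sI_{Z_2}^{[q]}\Lt\sO_V(D-qh))$. This group is zero by Proposition \ref{p2}, since $D-qh\ge qb^{(0)}-k$. The sheaf $(\sO_V/\Delta^q)(D)$ is filtered by the sheaves $(\sO_V/\Delta)(D-\nu h)$ with $0\le\nu<q$, and $D-\nu h\ge qb^{(l-1)}-k$. So the last group is zero by $(*_{l-1})$, applied to the fixed sheaf $\sO_V/\Delta$. This proves $(*_l)$.

Taking $\sG=\sO_X$ we get $H^i(\sI_Z^{[q]}(qd-1))=0$ for large $q$. The direct image of $\sO(qd-1)$ under the $q$-th power Frobenius is $\sO(d-1)^{\oplus q^t}$. By the projection formula, $H^i(\sI_Z(d-1))=0$.

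Suppose now that the characteristic is $0$. Choose a finitely generated ring $R\subset K$ containing the $A_j$ and the coefficients of $F$. Invert in $R$ the differences of distinct points of each $A_j$, the nonzero values of $F$ on $\Omega$, and the primes up to $\max(\kappa/\delta,e_1,\dots,e_t)$. Since $e_j<n_j$, the polynomial $F$ vanishes on a flat exactly when it vanishes at the points of $\Omega$ in that flat. So the same flats occur in every fibre over $R$. The ideal of their union is locally monomial, hence flat over $R$ and compatible with base change. The theorem holds over the closed points of $\operatorname{Spec}R$, and by semicontinuity it holds over $K$.
\end{proof}

To apply this to codes we need the following form of an inequality of Nie and Wang \cite{nw}.

\begin{lemma}\label{l2}
Let $K$ be infinite, $S\subseteq\Omega$ and $0\le e_j<n_j$. There is a polynomial $F$, possibly zero, of degree at most $e_j$ in each $x_j$, whose zero set $M$ in $\Omega$ contains $S$ and satisfies
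$$|M|\prod_j\frac{e_j+1}{n_j}\le|S|.$$
\end{lemma}

\begin{proof}
Let $U$ be the space of polynomials with these degree bounds, and let $F$ be a general element of $U$ vanishing on $S$. Every element of $U$ which vanishes on $S$ then vanishes on $M$. So the image of $U$ in $K^M$ has dimension at most $|S|$.

Fix a monomial order. The standard monomials of the ideal of $M$ form a basis of $K^M$, and their exponents form a subset of $\prod[0,n_j-1]$ which is closed under decreasing coordinates. Imposing on such a set the condition that the $j$-th exponent be at most $e_j$ leaves a set of the same kind, with at least a fraction $(e_j+1)/n_j$ of the elements. Hence $U$ contains at least $|M|\prod(e_j+1)/n_j$ standard monomials.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
$(i)\Rightarrow(ii)$. Let $K$ have characteristic $0$ or at least $n=\max n_j$. Let $C_j$ have dimension $k_j\le r_jn_j$, and let $0\ne w\in\sum C^{(j)}$. If $n\le\kappa/\delta$, every decomposition satisfies $\sum n_j|w_j|_j\le tn^t\le t(\kappa/\delta)^t|w|$. So assume $n>\kappa/\delta$.

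We may assume that $K$ is algebraically closed: a decomposition over $\overline K$ descends by a $K$-linear projection $\overline K\to K$, which does not enlarge supports. The dual of $C_j$ is obtained from the Reed--Solomon code of dimension $d_j=n_j-k_j$ by rescaling the coordinates. Rescaling does not affect Definition \ref{d1}, so we may assume that $C_j^\perp$ consists of the polynomials of degree less than $d_j$.

Apply Lemma \ref{l2} to the support of $w$, with $e_j=\lfloor\delta n_j/\kappa\rfloor$. We obtain $F$ and $M=Z(F)\cap\Omega$, with $|M|\le(\kappa/\delta)^t|w|$. Let $U\subseteq K^M$ be spanned by the words of $C_j$ placed on the $j$-lines contained in $M$, for all $j$. We claim that $w\in U$.

Let $\varphi\in K^M$ be orthogonal to $U$. On each $j$-line in $M$ it has degree less than $d_j$. Hence, for each flat $W\subseteq Z(F)$, there is a unique section of $\sO_W(d-1)$ which agrees with $\varphi$ on $W\cap\Omega$. By uniqueness these sections agree on the intersections of the flats. The ideals of the flats are locally monomial, so they generate a distributive lattice, and the sections glue to a section of $\sO_{Z(F)}(d-1)$. By Theorem \ref{t1} it extends to a polynomial $\Phi$ of degree less than $d_j$ in each $x_j$. Such a polynomial is orthogonal to every $C^{(j)}$. Thus $\langle w,\varphi\rangle=\langle w,\Phi\rangle=0$, which proves the claim.

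We can therefore write $w=\sum w_j$, where $w_j\in C^{(j)}$ is supported on $j$-lines contained in $M$. For fixed $j$ these lines are disjoint, so
$$\sum_jn_j|w_j|_j\le t|M|\le t(\kappa/\delta)^t|w|.$$

$(ii)\Rightarrow(i)$. We adapt the examples of \cite{k} and \cite{dh}. Suppose $\sum r_j\ge1$. Take $p$ large, $A_j=\mathbb F_p$ and $k_j=\lfloor r_jp\rfloor$, so that $\sum k_j>p-t$. The polynomial
$$w=\prod_{i=t}^{p-1}(x_1+\dots+x_t-i)$$
has total degree $p-t$. Each of its monomials has degree less than $k_j$ in some $x_j$, so $w\in\sum C^{(j)}$. Its support has $tp^{t-1}$ points and meets every $j$-line in exactly $t$ points. Any decomposition therefore uses at least $p^{t-1}$ lines, and $\rho\le t/p$. This contradicts $(ii)$.
\end{proof}

\begin{remark}
The hypothesis on the characteristic cannot be omitted. Ding and Hsieh \cite{dh} observed that three Reed--Solomon codes of rate above $1/4$ may fail to expand in characteristic $2$. More generally, let $s=\lfloor(t-1)/(p-1)\rfloor$, $Q=p^\nu$ with $\nu>s$, and $A_j=\mathbb F_Q$. The indicator function of the hyperplane $\sum x_j=0$ is
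$$w=1-\prod_{i=0}^{\nu-1}\big(x_1^{p^i}+\dots+x_t^{p^i}\big)^{p-1}.$$
Only $s(p-1)<t$ of the factors have $i\ge\nu-s$, so in each monomial some exponent is less than $Q/p^s$. Counting lines as above, the $t$ codes of rate $p^{-s}$ have $\rho\le1/Q$. For $p=2$ this rate is $2^{1-t}$, which is less than $1/t$ when $t\ge3$. We do not determine the threshold when $p$ is fixed and the lengths grow.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ar} D. Arapura, \emph{Frobenius amplitude and strong vanishing theorems for vector bundles}, Duke Math. J. 121 (2004).
\bibitem{ab} F. Ardila and A. Boocher, \emph{The closure of a linear space in a product of lines}, J. Algebraic Combin. 43 (2016).
\bibitem{bm} E. Ballico and F. Malaspina, \emph{Regularity and cohomological splitting conditions for vector bundles on multiprojective spaces}, J. Algebra 345 (2011).
\bibitem{crs} E. Chattopadhyay, N. Ringach and N. Spooner, \emph{Product expansion of random codes via analytic techniques}, arXiv:2610.02512.
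\bibitem{chlt} Y. Chen, M. M.-Y. Huang, Y. Liu and E.-C. Tang, \emph{Cubical sheaf complexes with constant expansion with applications to asymptotically good qLTCs}, arXiv:2609.28028.
\bibitem{dh} C. Ding and M.-H. Hsieh, \emph{Uniform three-fold product expansion of algebraic-geometry codes over a fixed field}, arXiv:2611.08172.
\bibitem{dlv} I. Dinur, T.-C. Lin and T. Vidick, \emph{Expansion of higher-dimensional cubical complexes with application to quantum locally testable codes}, FOCS 2024.
\bibitem{ei} D. Eisenbud, \emph{Commutative algebra with a view toward algebraic geometry}, Springer, 1995.
\bibitem{ev} H. Esnault and E. Viehweg, \emph{Lectures on vanishing theorems}, Birkh\"auser, 1992.
\bibitem{gj} W. Gay and F. G. Jeronimo, \emph{Asymptotically good quantum locally testable codes}, arXiv:2609.20780.
\bibitem{gg} L. Golowich and V. Guruswami, \emph{Near-asymptotically-good quantum codes with transversal CCZ gates and sublinear-weight parity-checks}, arXiv:2510.06798.
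\bibitem{h} R. Hartshorne, \emph{Algebraic geometry}, Springer, 1977.
\bibitem{k} G. Kalachev, \emph{High-dimensional expansion of product codes is stronger than robust and agreement testability}, arXiv:2308.02889.
\bibitem{kp1} G. Kalachev and P. Panteleev, \emph{Two-sided robustly testable codes}, arXiv:2206.09973.
\bibitem{kp2} G. Kalachev and P. Panteleev, \emph{Maximally extendable product codes are good coboundary expanders}, FOCS 2025, arXiv:2501.01411.
\bibitem{lll} Y. Li, Z. Li and Z.-W. Liu, \emph{Transversal non-Clifford gates on almost-good quantum LDPC and quantum locally testable codes}, arXiv:2604.01874.
\bibitem{ms} D. Maclagan and G. G. Smith, \emph{Multigraded Castelnuovo--Mumford regularity}, J. Reine Angew. Math. 571 (2004).
\bibitem{mr} V. B. Mehta and A. Ramanathan, \emph{Frobenius splitting and cohomology vanishing for Schubert varieties}, Ann. of Math. 122 (1985).
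\bibitem{m} D. Mumford, \emph{Lectures on curves on an algebraic surface}, Princeton University Press, 1966.
\bibitem{nw} Z. Nie and A. Y. Wang, \emph{Hilbert functions and the finite degree Zariski closure in finite field combinatorial geometry}, J. Combin. Theory Ser. A 134 (2015).
\bibitem{ps} A. Polishchuk and D. A. Spielman, \emph{Nearly-linear size holographic proofs}, STOC 1994.
\end{thebibliography}

\end{document}
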